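# Exponential Control of the Electric Potential and the Area Law for Charge Fluctuations in Quantum Coulomb Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider three-dimensional quantum Coulomb systems in grand canonical equilibrium, at any temperature $T\ge0$ and any density. For electrons in a crystal or in jellium, we bound exponential moments of the local particle number and of the locally averaged electric potential, uniformly in position and volume. For these systems, and for the plasma of electrons and quantum nuclei, we prove that the mean square charge in a ball, averaged over its centre, is at most a constant times its surface area. No decay of correlations is assumed.

## 1 Introduction and Main Results

### 1.1 Introduction

Matter is expected to screen electric charge. A basic consequence should be that the net charge in a large region fluctuates much less than the number of particles in it: its variance should grow like the surface and not like the volume. This paper proves such an area law for quantum Coulomb systems.

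The particles move in a bounded open set $\Lambda\subset\mathbb R^3$ with Dirichlet boundary conditions. On Fock space, the grand canonical Hamiltonian is

$$H=\sum_j\big(-\alpha_j\Delta_{x_j}+q_jV(x_j)-\mu_j\big)+\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|},\qquad V=\nu*|\cdot|^{-1}.\tag{1.1}$$

The parameters $\alpha_j>0$, $q_j$ and $\mu_j\in\mathbb R$ depend only on the species of particle $j$, and each species has finitely many spin states. Electrons are fermions of charge $-1$. We treat two models.

* **(F) Fixed background.** There are only electrons, and $\nu$ is a positive measure. Examples are point nuclei, periodic or not, and jellium.
* **(P) Plasma.** Here $\nu=0$. There are electrons and one species of quantum nuclei of charge $z>0$, which may be bosons or fermions.

For $T>0$, $\langle\cdot\rangle$ denotes the Gibbs state $e^{-H/T}/\operatorname{tr}e^{-H/T}$. For $T=0$, it denotes any mixture of ground states of $H$ with definite particle numbers. The total charge and its potential are

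$$\sigma=\nu+\sum_jq_j\delta_{x_j},\qquad \Phi=\sigma*|\cdot|^{-1}.$$

The area law is the statement that, uniformly in the volume,

$$\langle\sigma(B_R)^2\rangle\le CR^2\tag{1.2}$$

for balls $B_R$ of radius $R$ in a homogeneous or translation averaged state.

The thermodynamic limit of the free energy of (1.1) is well understood [LL, LN, F, HLS]. Energy bounds, however, only lead to $R^4$ in (1.2). Martin and Yalcin [MY] derived the area law for classical systems from assumptions on the decay of correlations. See [Leb] for further results, and [M] for the quantum case, again under such assumptions. The decay is known for classical systems at weak coupling [BF, I]. For quantum systems, exponential decay is expected to be false [AM].

Without decay assumptions, the classical one-component gas is known to satisfy local laws [AS] and overcrowding estimates [T1]. Fluctuations smaller than the volume were proved in two dimensions [Le] and for a hierarchical model in three dimensions [C]. We refer to [L1, L2] for surveys of open problems. To our knowledge, neither (1.2) nor the weaker bound $o(R^3)$ was known for three-dimensional quantum Coulomb systems at general density and temperature.

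### 1.2 Main Results

**Assumption 1.1.**

(i) Every $x\in\Lambda$ lies within distance $6$ of a point $y$ with $B(y,3)\subset\Lambda$.

(ii) $\nu$ is supported in $\overline\Lambda$, and $\nu(B(x,1))\le Z$ for all $x\in\mathbb R^3$.

(iii) $\nu(B(x,6))\ge Z_0>0$ for all $x\in\Lambda$.

Large balls and cubes satisfy (i). The numerical radii only fix the unit of length, since the $\alpha_j$ are arbitrary. Throughout, the constants $c,C,\kappa>0$ may depend on $\alpha_j,z,Z,Z_0$, on the numbers of spin states, and on upper bounds for $T$ and $|\mu_j|$. They do not otherwise depend on $\Lambda$ or $\nu$.

Let $\eta$ be the normalized indicator function of the unit ball. We define the locally averaged potential and a local particle number by

$$\varphi=\eta*\Phi,\qquad \mathcal N_y=\sum_j(1+|x_j-y|)^{-4}.$$

**Theorem 1.2.** *Consider model (F) at any $T\ge0$, under Assumption 1.1 (i), (ii). There are $\kappa,C>0$ such that for all $y\in\mathbb R^3$*

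$$\big\langle\exp\big(\kappa\mathcal N_y+\kappa\varphi(y)_+\big)\big\rangle\le C,\tag{1.3}$$

*and the expected kinetic energy in $B(y,1)$ is at most $C$. If (iii) holds as well, then*

$$\big\langle\exp\big(\kappa|\varphi(y)|\big)\big\rangle\le C,\qquad\int_{B(y,1)}\langle\Phi(x)^2\rangle\,dx\le C.\tag{1.4}$$

**Theorem 1.3 (Area law).** *Let $T\ge0$. In model (F), under Assumption 1.1, we have for all $x\in\mathbb R^3$ and $R\ge1$*

$$\frac1{|B_R|}\int_{B(x,R)}\big\langle\sigma(B(y,R))^2\big\rangle\,dy\le CR^2.\tag{1.5}$$

*In model (P), under Assumption 1.1 (i), we have for all $R>0$*

$$\frac1{|\Lambda|}\int_{\operatorname{dist}(y,\Lambda^c)>R+2}\big\langle\sigma(B(y,R))^2\big\rangle\,dy\le CR^2.\tag{1.6}$$

In the thermodynamic limit, the order $R^2$ is exact.

**Corollary 1.4.** *In either setting of Theorem 1.3, let $\Lambda$ run through cubes of side $L\to\infty$, with all other constants fixed. View the system from an independent point, uniformly distributed in $\Lambda$. The laws of the positive and the negative charges are then tight in the vague topology. Every limit $\sigma$ is stationary and satisfies $\mathbb E\,\sigma(B_R)^2\le CR^2$ for all $R>0$. Moreover,*

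$$\lim_{R\to\infty}\frac1R\int_0^R\frac{\mathbb E\,\sigma(B_r)^2}{r^2}\,dr$$

*exists, and it is strictly positive unless $\sigma=0$ almost surely.*

**Remark 1.5 (Method and related ideas).** The proof of Theorem 1.2 adapts the argument by which Behrmann, Brennecke and Rademacher [BBR] control the excitations of a Bose–Einstein condensate; see also [NR, MP]. They apply a coercivity bound to an exponentially weighted state and absorb the commutator with the weight when the exponent is small. They close the estimate by a supremum over a low-energy spectral subspace. Here the energy is extensive, so coercivity has to be local. We obtain it by inserting or removing one particle, and we take the supremum over the centre $y$.

Particle insertion goes back to Widom [W]. Related arguments control the potential of the classical gas in Thoma's work [T1, T2]. Positive temperatures are handled by the energy–entropy inequality [Ro, FV]. The spectral criterion for a point process to have a stationary potential appears, in the plane, in [SWY].

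As we recall them, the machine-generated preprints [O] on the ionization conjecture also estimate screened potentials by inserting and deleting electrons. We have not been able to compare with them, and their local estimates for molecular ground states may overlap with the case $T=0$ of (1.3). We do not use them.

**Remark 1.6 (Large deviations).** For $f\in C_c^\infty(\mathbb R^3)$ we have $\int\eta*f\,d\sigma=-(4\pi)^{-1}\int\varphi\,\Delta f$. By (1.4) and Jensen's inequality, the probability that $|\int\eta*f\,d\sigma|$ exceeds $t\|\Delta f\|_1$ is at most $Ce^{-ct}$. For a smooth function varying on the scale $R$, this gives fluctuations of order at most $R$, with no average over translations. Independent particles would give $R^{3/2}$.

**Remark 1.7 (Scope).** All results are grand canonical, and Theorem 1.3 involves an average over the centre. For model (P) we control the potential only in mean square and on spatial average. We make no claim about the decay of correlations.

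### 1.3 Structure of the paper

Section 2 presents the idea in its simplest form, a mean square bound for the plasma. Section 3 proves Theorem 1.2 by means of exponential weights. The two propositions behind these sections are proved in Section 4. In Section 5 we deduce Theorem 1.3 and Corollary 1.4. Appendix A contains the a priori bounds.

## 2 Mean Square Bound for the Plasma

Set $g=\eta*|\cdot|^{-1}$ and $Y=|\cdot|^{-1}-g$. Then $g(x)=(3-|x|^2)/2$ for $|x|\le1$, and $g(x)=|x|^{-1}$ otherwise. In particular, $Y\ge0$ is supported in the closed unit ball, and $Y\ge\frac12$ on $B(0,\frac12)$. We have

$$\varphi=g*\sigma,\qquad\Phi-\varphi=Y*\sigma,\qquad\sum_j|\nabla_{x_j}\varphi(y)|^2\le C\mathcal N_y.\tag{2.1}$$

Adding or deleting one particle changes $\varphi(y)$ by at most $C$. We write $N$ for the total number of particles, $n_y$ for the number in $B(y,2)$, and $\Lambda^\circ=\{y:\operatorname{dist}(y,\Lambda^c)>2\}$.

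A *weight* is a function $F\ge0$ of the particle positions with three properties. It is symmetric within each species, it is Lipschitz for fixed particle numbers, and $F+|\nabla F|\le be^{bN}$ for some $b$. Here $\nabla$ is the gradient in all positions. We let $F^\sharp(X)$ be the supremum of $F$ over all configurations that differ from $X$ by adding or deleting at most one particle. By Lemma A.1, all exponential moments of $N$ are finite, so the expectations of weights below are finite.

**Proposition 2.1 (Insertion).** *Consider model (P), or model (F) under Assumption 1.1 (ii). Let $q$ be the charge of one of the species. For every weight $F$ and every $y\in\Lambda^\circ$,*

$$-q\,\langle F^2\varphi(y)\rangle\le C\big\langle(1+n_y^{2/3})(F^\sharp)^2+|\nabla F|^2\big\rangle.\tag{2.2}$$

The proof is given in Section 4.2. In the plasma both signs of $q$ are available, and this is all we need.

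**Theorem 2.2.** *In model (P), under Assumption 1.1 (i), $\int_{\Lambda^\circ}\langle\Phi(y)^2\rangle\,dy\le C|\Lambda|$.*

*Proof.* Let $f(t)=\min\{t_+,\sqrt{t_+}\}$. Then

$$|f'|\le1,\qquad f(t)^2\le|t|,\qquad tf(t)^2\ge t_+^2-1.$$

Apply (2.2) to the electrons with $F=f(\varphi(y))$, and to the nuclei with $F=f(-\varphi(y))$. Together with (2.1), this gives

$$\langle\varphi(y)^2\rangle\le C\big\langle(1+|\varphi(y)|)(1+n_y^{2/3})+\mathcal N_y\big\rangle.$$

By the Cauchy–Schwarz inequality, $\langle\varphi(y)^2\rangle\le C\langle1+n_y^{4/3}+\mathcal N_y\rangle$. We integrate over $\Lambda^\circ$ and use $\int\mathcal N_y\,dy=CN$. The claim now follows from (A.1). ∎

## 3 Exponential Weights and Proof of Theorem 1.2

In this section we consider model (F) under Assumption 1.1 (i), (ii). We write $\alpha,\mu$ for the parameters of the electrons, and $\langle\cdot\rangle=\sum_np_n\langle\psi_n,\cdot\,\psi_n\rangle$ with eigenvectors $\psi_n$ of $H$. Inserting an electron controls $\varphi$ from above. The other bounds come from removing one.

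**Proposition 3.1 (Removal).** *Let $\chi\in C_c^\infty(\mathbb R^3;[0,1])$, and set $\chi_i=\chi(x_i)$ and $S=\sum_i\chi_i^2$. For a weight $F$, let $\mathcal T=\sum_np_n\sum_i\|\nabla_i(\chi_iF\psi_n)\|^2$. Then*

$$\begin{aligned}&\frac\alpha4\mathcal T+\Big\langle F^2\sum_i\chi_i^2\Big(\sum_{j\ne i}Y(x_i-x_j)-\varphi(x_i)\Big)\Big\rangle\\&\qquad\le C\Big\langle(1+S)(F^\sharp)^2+S|\nabla F|^2+F^2\sum_i|\nabla\chi(x_i)|^2\Big\rangle.\end{aligned}\tag{3.1}$$

*The constant depends on $\chi$ only through the diameter of its support.*

The proof is given in Section 4.3. We also need some elementary potential theory. Let $A_R\varphi(y)$ be the mean of $\varphi$ over $B(y,R)$, and let $Y_R=R^{-1}Y(\cdot/R)$. Then

$$\varphi(y)-A_R\varphi(y)=(Y_R*\eta*\sigma)(y)\le(Y_R*\eta*\nu)(y)\le C_R.\tag{3.2}$$

It follows that

$$M_y:=\sup_{B(y,13)}\varphi_+\le C+C\,A_{14}(\varphi_+)(y).\tag{3.3}$$

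For $\gamma\in\mathbb R$, set $G_\gamma(y)=\langle e^{\gamma\varphi(y)}\rangle$. By Lemma A.1 and dominated convergence, $G_\gamma$ is continuous and tends to $1$ at infinity. It is subharmonic where $\operatorname{dist}(y,\Lambda)>1$, because $\varphi$ is harmonic there. With $\Lambda_+=\{y:\operatorname{dist}(y,\Lambda)<2\}$, the maximum principle gives

$$\sup_{\mathbb R^3}G_\gamma\le\max\Big\{1,\ \sup_{\Lambda_+}G_\gamma\Big\}.\tag{3.4}$$

*Proof of Theorem 1.2.* For $\gamma,\kappa\in(0,1]$, define

$$\mathsf P(\gamma)=\sup_y\big\langle e^{\gamma\varphi(y)_+}\big\rangle,\qquad\mathsf Q(\kappa)=\sup_y\big\langle e^{\kappa\mathcal N_y}\big\rangle.$$

Both are finite, although at this point not uniformly in $\Lambda$. Constants depend on $\gamma$ or $\kappa$ only when a subscript says so.

*Step 1: the potential from above.* Let $y\in\Lambda^\circ$, and apply (2.2) with $F=e^{\gamma\varphi(y)/2}$. We have $F^\sharp\le CF$, $|\nabla F|^2\le C\gamma^2\mathcal N_yF^2$ and $n_y^{2/3}\le C_\gamma+\gamma^2\mathcal N_y$. Hence

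$$\big\langle e^{\gamma\varphi(y)}\varphi(y)\big\rangle\le\big\langle e^{\gamma\varphi(y)}U\big\rangle,\qquad U=C_\gamma+C_1\gamma^2\mathcal N_y.$$

By convexity, $e^{\gamma U}\ge e^{\gamma\varphi}+\gamma e^{\gamma\varphi}(U-\varphi)$. Taking expectations gives

$$G_\gamma(y)\le C_\gamma\mathsf Q(C_1\gamma^3)=:G_0\qquad\text{for }y\in\Lambda^\circ.$$

Now let $y\in\Lambda_+$. By Assumption 1.1 (i), $B(y,9)$ contains a unit ball that lies in $\Lambda^\circ$. With $\theta=9^{-3}$, (3.2) and Jensen's inequality give

$$G_\gamma(y)\le e^{C\gamma}A_9G_\gamma(y)\le e^{C\gamma}\big((1-\theta)\sup G_\gamma+\theta G_0\big).$$

For small $\gamma$ we have $e^{C\gamma}(1-\theta)\le1-\theta/2$. By (3.4), we conclude that

$$\mathsf P(\gamma)\le C_\gamma\,\mathsf Q(C_1\gamma^3)\qquad\text{for all small }\gamma.\tag{3.5}$$

*Step 2: the particle number.* Let $\chi$ be the translate to $y$ of a fixed function, supported in $B(y,\frac14)$ and equal to $1$ on $B(y,\frac18)$. Write $S=S_y$, and apply (3.1) with $F=e^{\kappa S/2}$. We have $F^\sharp\le CF$, $|\nabla F|^2\le C\kappa^2SF^2$ and

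$$\sum_i\chi_i^2\sum_{j\ne i}Y(x_i-x_j)\ge\tfrac12(S^2-S).$$

Therefore

$$\tfrac12\langle e^{\kappa S}S^2\rangle\le\big\langle e^{\kappa S}\big(SM_y+C(1+\mathcal N_y)+C\kappa^2S^2\big)\big\rangle.$$

For small $\kappa$, the commutator term $C\kappa^2S^2$ can be absorbed on the left. This yields

$$\langle e^{\kappa S}(S^2-U^2)\rangle\le0,\qquad U=C\big(1+M_y+\mathcal N_y^{1/2}\big)\ge1.$$

On the event $\{S>2U\}$ we have $S^2-U^2\ge1$. Thus

$$\langle e^{\kappa S}\mathbf 1_{S>2U}\rangle\le\langle e^{\kappa S}(U^2-S^2)_+\rangle\le\langle U^2e^{\kappa U}\rangle,$$

and so $\langle e^{\kappa S}\rangle\le C_\kappa\langle e^{2\kappa U}\rangle$. By (3.3),

$$2\kappa U\le C+C\kappa A_{14}(\varphi_+)(y)+\kappa^2\mathcal N_y.$$

The Cauchy–Schwarz and Jensen inequalities then give

$$\sup_y\langle e^{\kappa S_y}\rangle\le C_\kappa\,\mathsf P(C_2\kappa)^{1/2}\,\mathsf Q(2\kappa^2)^{1/2}.\tag{3.6}$$

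*Step 3: closing the estimate.* Let $\omega$ be the probability density proportional to $(1+|\cdot|)^{-4}$. There is $c_0>0$ such that $c_0\mathcal N_y\le\int\omega(y-y')S_{y'}\,dy'$. By Jensen's inequality, $\mathsf Q(c_0\kappa)$ is therefore at most the left side of (3.6).

Fix $\kappa$ so small that (3.6) holds, that (3.5) holds for $\gamma=C_2\kappa$, and that both $C_1C_2^3\kappa^3$ and $2\kappa^2$ are at most $c_0\kappa/2$. Then

$$\mathsf Q(c_0\kappa)\le C_\kappa\,\mathsf Q(c_0\kappa/2)\le C_\kappa\,\mathsf Q(c_0\kappa)^{1/2}.$$

Since $\mathsf Q(c_0\kappa)$ is finite, it is bounded by $C_\kappa^2$. Combined with (3.5) and the Cauchy–Schwarz inequality, this proves (1.3) after decreasing $\kappa$. By (3.3), there is also $\kappa_0>0$ with

$$\sup_y\langle e^{\kappa_0W_y}\rangle\le C,\qquad W_y=1+\mathcal N_y+M_y.\tag{3.7}$$

From now on, let $\chi$ be the translate to $y$ of a fixed function, supported in $B(y,12)$ and equal to $1$ on $B(y,11)$. With $F=1$, (3.1) gives $\mathcal T\le C\langle W_y^2\rangle\le C$. This is the bound on the local kinetic energy.

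*Step 4: the potential from below.* Assume (iii), let $y\in\Lambda_+$, and write $t=-\varphi(y)$ and $W=W_y$. On $B(y,13)$, the function $v=M_y-\varphi$ is nonnegative and satisfies $|\Delta v|\le C(1+\mathcal N_y)$. Harnack's inequality gives

$$t\le v(y)\le C\big(v(x)+1+\mathcal N_y\big)\qquad\text{for }x\in B(y,12).$$

Hence $-\varphi(x)\ge ct-W$ on the support of $\chi$. Since $\chi$ is smooth and nonnegative, we have $|\nabla\chi|^2\le C\chi$, and so

$$\sum_i|\nabla\chi(x_i)|^2\le C(S\mathcal N_y)^{1/2}\le C(1+SW).$$

We apply (3.1) with $F=e^{\gamma t/2}$ and drop $\mathcal T$ and the terms containing $Y$. With $G=\sup G_{-\gamma}$, we obtain

$$\big\langle e^{\gamma t}S\,(t-C_3W)\big\rangle\le C\langle e^{\gamma t}\rangle\le CG.\tag{3.8}$$

Fix $\gamma\le1$ with $C_3\gamma\le\kappa_0/2$. For every $K\ge1$, the function $s\mapsto e^{\gamma s}(1-s/K)$ is bounded above on $\mathbb R$. Consequently,

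$$e^{\gamma t}\le K^{-1}e^{\gamma t}(t-C_3W)+C_{K,\gamma}e^{C_3\gamma W}.$$

We multiply by $S$ and use $S\le CW$ in the last term. By (3.7) and (3.8),

$$\langle e^{\gamma t}S\rangle\le CG/K+C_{K,\gamma}.\tag{3.9}$$

On the event $\{S<1\}$ there is no electron in $B(y,11)$. By (iii), $\eta*\nu$ has mass at least $Z_0$ in $B(y,9)$, and $Y_{10}$ is bounded below there. The identity in (3.2) therefore gives $\varphi(y)\ge A_{10}\varphi(y)+c_1$ on this event, with $c_1>0$. Jensen's inequality and (3.9) yield

$$G_{-\gamma}(y)\le e^{-c_1\gamma}G+CG/K+C_{K,\gamma}.$$

Choose $K$ such that $e^{-c_1\gamma}+C/K<1$. Then (3.4) implies $G\le C$, which together with (1.3) proves the first bound in (1.4). The second one follows from the first, from (1.3), and from $\|Y*\sigma\|_{L^2(B(y,1))}\le C(1+\mathcal N_y)$. ∎

## 4 Analysis of Insertion and Removal

### 4.1 Two general facts

Let $(\psi_n)$ be an orthonormal basis of eigenvectors of $H$ that have definite particle numbers and diagonalize the state. Denote their energies by $E_n$ and their probabilities by $p_n$. Let $\mathfrak h$ be the quadratic form of $H$. For fixed particle numbers, its domain consists of the $H_0^1$ functions with the correct symmetry. We extend $\mathfrak h$ by the same formula to functions without symmetry.

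Let $A$ be an operator that changes one particle number by one, is bounded for fixed particle numbers, and maps each $\psi_n$ into the form domain. Set

$$\delta_n(A)=\mathfrak h(A\psi_n)-E_n\|A\psi_n\|^2=\sum_m(E_m-E_n)|\langle\psi_m,A\psi_n\rangle|^2.$$

For $T>0$ and $\varepsilon\ge0$, the inequality $\log s\ge1-1/s$ gives

$$p_n(E_m-E_n+\varepsilon)=Tp_n\log\big(p_ne^{\varepsilon/T}/p_m\big)\ge-Te^{-\varepsilon/T}p_m.$$

This yields the energy–entropy inequality

$$p_n\big(\delta_n(A)+\varepsilon\|A\psi_n\|^2\big)\ge-Te^{-\varepsilon/T}\sum_mp_m|\langle\psi_m,A\psi_n\rangle|^2.\tag{4.1}$$

Summed over $n$, the right side equals $-Te^{-\varepsilon/T}\langle AA^*\rangle$. For $T=0$, (4.1) holds with right side zero, by the variational principle.

The second fact is the localization formula. Let $F_1,\dots,F_k$ be real Lipschitz functions such that $\sum_lF_l^2$ is symmetric. Testing the eigenvalue equation against $\sum_lF_l^2\psi_n$ gives

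$$\sum_l\big(\mathfrak h(F_l\psi_n)-E_n\|F_l\psi_n\|^2\big)=\sum_{l,j}\alpha_j\|(\nabla_jF_l)\psi_n\|^2.\tag{4.2}$$

### 4.2 Proof of Proposition 2.1

We place the new particle in a ball that contains no other particle. This removes all exchange terms and makes Newton's theorem applicable.

Fix a real, radial, $L^2$-normalized $u\in C_c^\infty(B(0,1))$, and set $u_r=r^{-3/2}u(\cdot/r)$. For $w\in B(y,1)$ and a configuration $X=(x_j)$ of all species, let

$$r=r_w(X)=\tfrac12\min\big\{1,\ \min_j|x_j-w|\big\}.$$

This function is Lipschitz in $X$, with $|\nabla r|\le\frac12$. Let $\psi=\psi_n$ contain $k$ particles of the chosen species. We give the new particle a fixed spin state and define

$$\xi(x,X)=u_{r(X)}(x-w)\,F(X)\,\psi(X).$$

Hardy's inequality shows that $\psi/r\in L^2$. Cutting off the region $r<\epsilon$ and letting $\epsilon\to0$, we see that $\xi\in H^1_0$.

Let $A_w\psi$ be $(k+1)^{-1/2}$ times the sum of the $k+1$ signed permuted copies of $\xi$ that gives the correct symmetry. Where $\xi\neq0$, the particle $x$ is the unique particle nearest to $w$. The copies therefore live on disjoint sets, and

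$$\|A_w\psi\|=\|F\psi\|,\qquad\mathfrak h(A_w\psi)=\mathfrak h(\xi).$$

In particular, $A_w=IF$ for an isometry $I$. Let $\widetilde F$ be the value of $F$ after the particle nearest to $w$ has been deleted. Then $IF=\widetilde FI$ and $\widetilde F$ commutes with the projection $II^*$, so

$$A_wA_w^*=\widetilde FII^*\widetilde F\le(F^\sharp)^2.\tag{4.3}$$

We now compute $\mathfrak h(\xi)$. Since $\int u_r\,\partial_ru_r=0$, there are no cross terms in the kinetic energy, and $\|\nabla u_r\|^2+\|\partial_ru_r\|^2=Cr^{-2}$. By Newton's theorem, the new particle interacts with the others exactly like a point charge at $w$. Its interaction with the background differs from $qV(w)$ by at most $|q|V_{\rm loc}(w)$, where

$$V_{\rm loc}(w)=\int_{B(w,1)}\frac{d\nu(x)}{|x-w|}.$$

Combining this with (4.2), we find for almost every $w$

$$\delta_n(A_w)\le\Big\langle\psi_n,\Big[F^2\big(q\Phi(w)+Cr_w^{-2}+CV_{\rm loc}(w)+C\big)+C|\nabla F|^2\Big]\psi_n\Big\rangle.\tag{4.4}$$

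Next we average over $w\in B(y,1)$. The mean of $\Phi(w)$ is $\varphi(y)$, and the mean of $V_{\rm loc}$ is at most $CZ$. For $s<\frac12$, the set $\{w\in B(y,1):r_w<s\}$ has measure at most $C\min\{1,n_ys^3\}$. Hence

$$\int_{B(y,1)}r_w^{-2}\,dw\le C+C\int_0^{1/2}\min\{1,n_ys^3\}\,\frac{ds}{s^3}\le C(1+n_y^{2/3}).$$

We insert (4.4) into (4.1) with $\varepsilon=0$, average over $w$, sum over $n$, and use (4.3). This gives (2.2). ∎

### 4.3 Proof of Proposition 3.1

Choose a cube $\mathcal C$ that contains the support of $\chi$ in its interior. Let $(f_b)$ be an orthonormal basis of Dirichlet eigenfunctions of $-\Delta$ on $\mathcal C$, including spin, with eigenvalues $\lambda_b$. With $a(\cdot)$ the annihilation operator, set

$$A_b=a(\mathbf 1_\Lambda\chi f_b)F,\qquad\mathcal T_n=\sum_i\|\nabla_i(\chi_iF\psi_n)\|^2.$$

Parseval's identity gives $\sum_b\lambda_b\|A_b\psi_n\|^2=\mathcal T_n$.

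Deleting electron $i$ removes the operator $-\alpha\Delta_i-\Phi_i-\mu$ from $H$, where

$$\Phi_i=V(x_i)-\sum_{j\ne i}\frac1{|x_i-x_j|}=\varphi(x_i)+g(0)+(Y*\nu)(x_i)-\sum_{j\ne i}Y(x_i-x_j).$$

We use Parseval's identity again, and then (4.2) for the functions $\chi_iF$. The result is

$$\sum_b\delta_n(A_b)=-\alpha\mathcal T_n+\Big\langle\psi_n,\sum_i\Big[\chi_i^2F^2(\Phi_i+\mu)+\alpha|\nabla(\chi_iF)|^2\Big]\psi_n\Big\rangle.\tag{4.5}$$

Here

$$\sum_i|\nabla(\chi_iF)|^2\le2S|\nabla F|^2+2F^2\sum_i|\nabla\chi(x_i)|^2.$$

For the singular term, recall that $|x-x'|^{-1}\le-\epsilon\Delta_x+(4\epsilon)^{-1}$ for all $\epsilon>0$. Only a bounded amount of background charge lies within distance $1$ of $\mathcal C$. Therefore

$$\Big\langle\psi_n,\sum_i\chi_i^2F^2\,(Y*\nu)(x_i)\,\psi_n\Big\rangle\le\frac\alpha4\mathcal T_n+C\langle\psi_n,SF^2\psi_n\rangle.\tag{4.6}$$

It remains to bound $A_bA_b^*$. For a $k$-particle vector $\psi$ and a configuration $X$ of $k+1$ particles, the Cauchy–Schwarz inequality gives

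$$|(A_b^*\psi)(X)|^2\le\frac{F(X)^2S(X)}{k+1}\sum_{j=1}^{k+1}|f_b(x_j)|^2\,|\psi(X\setminus x_j)|^2.$$

Integrating, we obtain

$$A_bA_b^*\le(1+S)(F^\sharp)^2.\tag{4.7}$$

Now apply (4.1) to $A_b$ with $\varepsilon=\alpha\lambda_b/2$, and sum over $b$. The terms $\varepsilon\|A_b\psi_n\|^2$ add up to $\frac\alpha2\mathcal T_n$. After inserting (4.5) and (4.6), a quarter of $\alpha\mathcal T_n$ is left over. Finally we sum over $n$, using (4.7) and $T\sum_be^{-\alpha\lambda_b/2T}\le C$. This proves (3.1). ∎

## 5 Charge Fluctuations

With the convention $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$, we have

$$\frac{|k|^2}{4\pi}\widehat{\mathbf 1_{B_R}}(k)=R\,m(R|k|),\qquad m(s)=\frac{\sin s}s-\cos s,\qquad|m|\le2.\tag{5.1}$$

*Proof of Theorem 1.3.* Fix a configuration and a bounded open set $O$. Then $\mathbf 1_O\Phi\in L^2(\mathbb R^3)$, and the distribution $\sigma'=-(4\pi)^{-1}\Delta(\mathbf 1_O\Phi)$ agrees with $\sigma$ in $O$. Hence $\sigma(B(y,R))=(\sigma'*\mathbf 1_{B_R})(y)$ for almost every $y$ with $\operatorname{dist}(y,O^c)>R$. By (5.1) and Plancherel's theorem,

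$$\int_{\operatorname{dist}(y,O^c)>R}\sigma(B(y,R))^2\,dy\le4R^2\int_O\Phi^2.$$

Take expectations. The choice $O=B(x,2R)$ and (1.4) give (1.5). The choice $O=\Lambda^\circ$ and Theorem 2.2 give (1.6). ∎

*Proof of Corollary 1.4.* By (1.3), Assumption 1.1 (ii) and (A.1), the expected total charge of either sign is at most $C|\Lambda|$. This proves tightness of the charges.

For fixed $R$, the random origin has distance greater than $R+2$ from $\Lambda^c$ with probability tending to one. On this event, the expectation of $\int_{B_R}\Phi^2$ is at most $C|B_R|$, by (1.4) or Theorem 2.2. The potentials are therefore tight in $H^{-1}_{\rm loc}$, and along a subsequence they converge in law jointly with the charges.

The limit $(\sigma,\Phi)$ is stationary, because the law of the origin is asymptotically invariant under translations. It satisfies $-\Delta\Phi=4\pi\sigma$, and $\mathbb E\int_{B_1}\Phi^2\le C$ by lower semicontinuity. By Bochner's theorem, there is a positive measure $\rho$ of total mass at most $C$ such that

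$$\mathbb E\Big(\int f\,d\sigma\Big)^2=\int\Big|\frac{|k|^2}{4\pi}\hat f(k)\Big|^2d\rho(k)\qquad\text{for real }f\in C_c^\infty(\mathbb R^3).$$

Let $f$ run through mollifications of $\mathbf 1_{B_R}$. By stationarity, the sphere $\partial B_R$ almost surely carries no charge of either sign, so $\int f\,d\sigma\to\sigma(B_R)$ almost surely. By (5.1) and dominated convergence, the convergence also holds in mean square. Thus

$$\mathbb E\,\sigma(B_R)^2=R^2\int m(R|k|)^2\,d\rho(k)\le CR^2.$$

The mean of $m(r|k|)^2$ over $r\in[0,R]$ tends to $\frac12$ for $k\ne0$, and it vanishes for $k=0$. The limit in the statement therefore equals $\frac12\rho(\mathbb R^3\setminus\{0\})$. If this is zero, then $\int f\,d\sigma=0$ almost surely for every $f$, that is, $\sigma=0$. ∎

## A A Priori Bounds

We use the stability of matter with Yukawa interaction [CLY, Appendix]. It states that for all $a,z>0$ and any number of spin states there is $C$ such that, for any number of electrons and of nuclei of charge $z$ at arbitrary positions,

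$$a\sum_{\text{electrons}}(-\Delta_{x_j})+\sum_{i<j}q_iq_j\frac{e^{-|x_i-x_j|}}{|x_i-x_j|}\ge-CN.$$

**Lemma A.1.** *In both models, $H$ has compact resolvent, $e^{-H/T}$ is trace class for $T>0$, and $\langle e^{bN}\rangle<\infty$ for every $b$. In model (P), under Assumption 1.1 (i),*

$$\langle N\rangle+\int_\Lambda\langle n_y^{4/3}\rangle\,dy+\int_{\mathbb R^3}\langle(\Phi-\varphi)^2\rangle\le C|\Lambda|.\tag{A.1}$$

*Proof.* Let $\mathcal K_e$ and $\mathcal K_n$ be the kinetic energies of the electrons and the nuclei. In model (F) we have

$$H\ge\tfrac12\mathcal K_e-C_\nu N+\frac{N(N-1)}{2\operatorname{diam}\Lambda},$$

with a constant $C_\nu$ that depends on the total background charge. This implies the qualitative claims.

In model (P), set

$$\mathcal E=\sum_{i,j}q_iq_j\frac{1-e^{-|x_i-x_j|}}{|x_i-x_j|}=\frac1{2\pi^2}\int\frac{|\hat\sigma(k)|^2}{|k|^2(1+|k|^2)}\,dk,$$

where the diagonal terms equal $q_i^2$. Since $|\hat\eta(k)|+|\hat Y(k)|\le C(1+|k|^2)^{-1}$, we have

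$$\|\eta*\sigma\|_2^2+\|\Phi-\varphi\|_2^2\le C\mathcal E.\tag{A.2}$$

The Yukawa bound gives $H\ge\frac12\mathcal K_e+\mathcal K_n+\frac12\mathcal E-CN$.

Tile space by unit cubes $\mathcal C$, and let $n_{\mathcal C}$ be the number of electrons in $\mathcal C$. Neumann bracketing and the Pauli principle yield

$$\mathcal K_e\ge\sum_{\mathcal C}\big(c\,n_{\mathcal C}^{5/3}-Cn_{\mathcal C}\big).\tag{A.3}$$

By Assumption 1.1 (i), the $2$-neighbourhood of $\Lambda$ has volume at most $C|\Lambda|$. The numbers $N_e$ of electrons and $N_n$ of nuclei therefore satisfy, for every $\epsilon>0$,

$$N_e\le\epsilon\mathcal K_e+C_\epsilon|\Lambda|,\qquad zN_n=N_e+\int\eta*\sigma\le N_e+C|\Lambda|^{1/2}\mathcal E^{1/2}.$$

It follows that for every $b>0$

$$H\ge\tfrac14(\mathcal K_e+\mathcal K_n+\mathcal E)+bN-C_b|\Lambda|.\tag{A.4}$$

We compare with an ideal gas at negative chemical potential, using the min–max principle and $\operatorname{tr}e^{s\Delta_\Lambda}\le(4\pi s)^{-3/2}|\Lambda|$. This gives the qualitative claims, as well as $T\log\operatorname{tr}e^{-H/2T}\le C|\Lambda|$.

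Let $\mathsf S$ be the entropy of the Gibbs state. The Gibbs variational principle for $H$, with the vacuum as trial state, gives $\langle H\rangle-T\mathsf S\le0$. The same principle for $H/2$ gives $\frac12\langle H\rangle-T\mathsf S\ge-C|\Lambda|$. Hence $\langle H\rangle\le C|\Lambda|$. At $T=0$ we simply have $\langle H\rangle\le0$. By (A.4),

$$\langle\mathcal K_e+\mathcal E+N\rangle\le C|\Lambda|.\tag{A.5}$$

Finally, let $n'_y$ be the number of electrons in $B(y,4)$. Then $z$ times the number of nuclei in $B(y,2)$ is at most $n'_y+\int_{B(y,3)}\eta*\sigma$. Thus

$$n_y^{4/3}\le C\Big(1+(n_y')^{5/3}+\int_{B(y,3)}|\eta*\sigma|^2\Big).$$

Integrating over $y\in\Lambda$ and using (A.2), (A.3) and (A.5) proves (A.1). ∎

## References

[AM] A. Alastuey, Ph. A. Martin, Absence of exponential clustering in quantum Coulomb fluids, *Phys. Rev. A* 40 (1989).

[AS] S. Armstrong, S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, *Ann. Probab.* 49 (2021).

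[BBR] N. Behrmann, C. Brennecke, S. Rademacher, Exponential control of excitations for trapped BEC in the Gross-Pitaevskii regime, arXiv preprint (2025).

[BF] D. Brydges, P. Federbush, Debye screening, *Commun. Math. Phys.* 73 (1980).

[C] S. Chatterjee, Rigidity of the three-dimensional hierarchical Coulomb gas, *Probab. Theory Relat. Fields* 175 (2019).

[CLY] J. Conlon, E. H. Lieb, H.-T. Yau, The $N^{7/5}$ law for charged bosons, *Commun. Math. Phys.* 116 (1988).

[F] C. Fefferman, The thermodynamic limit for a crystal, *Commun. Math. Phys.* 98 (1985).

[FV] M. Fannes, A. Verbeure, Correlation inequalities and equilibrium states, *Commun. Math. Phys.* 55 (1977).

[HLS] C. Hainzl, M. Lewin, J. P. Solovej, The thermodynamic limit of quantum Coulomb systems I, II, *Adv. Math.* 221 (2009).

[I] J. Imbrie, Debye screening for jellium and other Coulomb systems, *Commun. Math. Phys.* 87 (1983).

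[L1] M. Lewin, Coulomb and Riesz gases: the known and the unknown, *J. Math. Phys.* 63 (2022).

[L2] M. Lewin, Some open mathematical problems concerning charged quantum particles, *C. R. Physique* 26 (2025).

[Le] T. Leblé, The two-dimensional one-component plasma is hyperuniform, arXiv:2104.05109.

[Leb] J. L. Lebowitz, Charge fluctuations in Coulomb systems, *Phys. Rev. A* 27 (1983).

[LL] E. H. Lieb, J. L. Lebowitz, The constitution of matter: existence of thermodynamics for systems composed of electrons and nuclei, *Adv. Math.* 9 (1972).

[LN] E. H. Lieb, H. Narnhofer, The thermodynamic limit for jellium, *J. Stat. Phys.* 12 (1975).

[M] Ph. A. Martin, Sum rules in charged fluids, *Rev. Mod. Phys.* 60 (1988).

[MP] D. Mitrouskas, P. Pickl, Exponential decay of the number of excitations in the weakly interacting Bose gas, arXiv preprint (2023).

[MY] Ph. A. Martin, T. Yalcin, The charge fluctuations in classical Coulomb systems, *J. Stat. Phys.* 22 (1980).

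[NR] P. T. Nam, S. Rademacher, Exponential bounds of the condensation for dilute Bose gases, *Trans. Amer. Math. Soc.* (2025).

[O] OpenAI, preprints on the ionization conjecture, github.com/openai/math (2026); cited from memory.

[Ro] G. Roepstorff, A stronger version of Bogoliubov's inequality and the Heisenberg model, *Commun. Math. Phys.* 53 (1977).

[SWY] M. Sodin, A. Wennman, O. Yakir, The random Weierstrass zeta function I, *J. Stat. Phys.* 190 (2023).

[T1] E. Thoma, Overcrowding and separation estimates for the Coulomb gas, *Comm. Pure Appl. Math.* 77 (2024).

[T2] E. Thoma, Non-rigidity properties of the Coulomb gas, arXiv preprint (2023).

[W] B. Widom, Some topics in the theory of fluids, *J. Chem. Phys.* 39 (1963).
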